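\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
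\newcommand{\bm}{\mathbf{m}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\HH}{\mathsf{H}}
\def\O{\mathcal{O}}
\def\eps{\varepsilon}

\title[Integral points and solvable groups]{Integral points of bounded height on varieties with a dense solvable orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Q$ on which a split solvable group acts with a dense orbit. Let $D\subset X$ be an invariant normal crossing divisor. We prove the logarithmic version of Manin's conjecture for the integral points of $X\setminus D$, with the expected leading constant. The main assumptions are that the generic stabilizer is connected, that the Picard group of $X\setminus D$ has no torsion, and that $X\setminus D$ does not map to a line on which the unipotent radical acts by translations. The last condition is automatic when the action on $X\setminus D$ extends to a reductive group, so the result applies to split spherical varieties of any rank. We deduce it from a Hardy--Littlewood formula for well-rounded subsets of the universal torsor. That formula follows from a uniqueness theorem for adelic measures invariant under the rational points of a solvable group.
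\end{abstract}
\maketitle

\section{Introduction}
Varieties with a large group action are a basic testing ground for conjectures about points of bounded height. The action turns a counting problem into a question about equidistribution in an adelic quotient. For rational points the expected answer is Manin's conjecture \cite{FMT} with the constant of Peyre \cite{Pey}. A version for integral points goes back to Chambert-Loir and Tschinkel \cite{CLT1,CLT3}, and was refined by Wilsch \cite{Wil2} and Santens \cite{San}. It predicts that most integral points lie near the deepest real strata of the boundary, apart from the strata near which some nonconstant regular function stays bounded.

Integral points have been counted on many varieties with a group action. We mention \cite{DRS,EM,BR,GOS} for affine symmetric varieties, \cite{CLT2} for partial compactifications of vector groups, \cite{CLT3,Wil2,San} for toric varieties and \cite{TBT,Chow} for two-sided partial compactifications of semisimple groups. Individual threefolds and surfaces were treated with universal torsors, see e.g.\ \cite{Wil1,DW}. For groups which are solvable but not commutative much less is available, and the results known to us concern rational points: see \cite{ST} for two-sided compactifications of unipotent groups, \cite{TT} for some compactifications of the $ax+b$ group, and \cite{BBDG} for spherical varieties of semisimple rank one. In this paper we count integral points for solvable groups of any dimension and rank.

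We consider a split connected solvable group $B$ over $\Q$ with unipotent radical $U$. It acts on a smooth projective variety $X$ with a dense orbit $X^\circ$ and preserves a divisor $D$. Let $W=X\setminus D$. We say that a $U$-variety \emph{has no translation quotient} if there is no regular function $\phi$ on it such that
$$\phi(ux)=\phi(x)+\eta(u)$$
for a nonzero homomorphism $\eta\colon U\to\Ga$. We make the following assumptions.
\begin{enumerate}[label=(A\arabic*)]
\item The stabilizers of the points of $X^\circ$ are connected. The components of $X\setminus X^\circ$ are geometrically irreducible.
\item All invertible functions on $W$ are constant, and $\Pic(W)$ has no torsion.
\item The divisor $D$ has strict normal crossings. A component of $X\setminus X^\circ$ which is not a part of $D$ contains no stratum of $D$. The class $-(K_X+D)$ is big.
\item The variety $W$ has no translation quotient.
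\end{enumerate}
A \emph{face} is a set of components of $D$ with a common real point. It is \emph{unobstructed} if all regular functions on the complement of the remaining components of $D$ are constant. Our main result is the following theorem.

\begin{thm*}[\ref{thm:main}]
Assume {\rm(A1)--(A4)}. If no face is unobstructed, then the integral points of $W$ are not Zariski dense. Otherwise let $d$ be the largest size of an unobstructed face. Outside a proper closed subset, the number of integral points of log anticanonical height at most $Y$ is
$$\big(c_{\rm fin}\,c_\infty+o(1)\big)\,Y(\log Y)^{\operatorname{rk}\Pic(W)+d-1}\,.$$
\end{thm*}
Here $c_{\rm fin}$ is a product of local densities and $c_\infty>0$ is a sum over the unobstructed faces of size $d$, see \eqref{eq:constants}. They have the form proposed in \cite{CLT3,Wil2}. The divisor $D$ may be empty, and then the constant is that of Peyre. Assumption (A4) comes for free when $B$ is a Borel subgroup of a reductive group acting on $W$.

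\begin{cor*}[\ref{cor:spherical}]
Let $X$ be a smooth projective toroidal spherical variety of a split reductive group and let $D$ be a reduced divisor stable under that group, with $-(K_X+D)$ big. If {\rm(A1)} and {\rm(A2)} hold, then the conclusion of the theorem holds for $X\setminus D$.
\end{cor*}

The count takes place on the universal torsor $V$ of $W$, as in \cite{Sal}. A group $G=\Gm^r\ltimes U$ acts on $V$ with a dense orbit $V^\circ$, whose complement is given by an equation $n_1\cdots n_r=0$. We call varieties of this kind admissible (Section \ref{s:admissible}). On them we count integral points in sets much more general than height balls, and no compactification is needed.

\begin{thm*}[\ref{thm:count}]
Let $V$ be admissible. Let $\mathcal R_Y\subset V^\circ(\R)$ be a well-rounded family of sets, on most of which all the functions $|n_\alpha|$ tend to infinity. Then for every compact open set $\mathcal V\subset V(\A_f)$
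$$\#\big(V(\Q)\cap(\mathcal R_Y\times\mathcal V)\big)=\big(\omega_f(\mathcal V)+o(1)\big)\,\omega_\infty(\mathcal R_Y)\,.$$
\end{thm*}
For the threefold $x_1n_1^a+x_2n_2^b=1$ this says that the Kloosterman fractions $\overline{n_1^a}/n_2^b$ are equidistributed modulo one, whatever the relative size of the two ranges (Example \ref{ex:kloosterman}).

Any limit of the normalized counting measures is a $G(\Q)$-invariant measure on the space $\Omega=G(\R)\times V(\A_f)$. Its average over $U(\A)/U(\Q)$ is easy to compute and equals the Tamagawa measure $\omega_\Omega$. The main step is to remove the averaging.

\begin{thm*}[\ref{thm:rigid}]
Let $\mu$ be a $G(\Q)$-invariant Radon measure on $\Omega$ whose average over $U(\A)/U(\Q)$ is $\omega_\Omega$. Then $\mu=\omega_\Omega$.
\end{thm*}
The proof combines several older ideas. We descend along a central series of $U$, one line at a time, as Furstenberg did for skew products \cite{Fur}. At each step we insert auxiliary prime factors into the $n_\alpha$, as in the criterion of Daboussi--Delange and K\'atai \cite{DD,Kat} and in Karatsuba's treatment of short Kloosterman sums \cite{Kar}. We use a few large primes and many smaller ones. A phase attached to the large primes carries too little information to be correlated with most of the smaller ones. This count is close in spirit to Tao's entropy decrement \cite{Tao}. Well-rounded sets come from \cite{DRS,EM}, and averages over a unipotent group were used to estimate height zeta functions in \cite{Str}.

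The method gives no error term. We do not treat other number fields, nonsplit groups, or torsion in $\Pic(W)$.

\tableofcontents

\section{Notations}
All varieties and groups are defined over $\Q$.

\subsection{Adeles and measures}
We write $\A=\R\times\A_f$ for the adeles and $e=\prod_v e_v$ for the standard character of $\A/\Q$. The kernel of $e_p$ is $\Z_p$. For a finite set of places $S$ let $\Q_S=\prod_{v\in S}\Q_v$. A nowhere vanishing form $\omega$ of top degree defines a measure $\omega_v$ on the $\Q_v$-points.

For a unipotent group $U$ the quotient $[U]=U(\Q)\backslash U(\A)$ is compact, and its Tamagawa measure is one \cite{Weil}. If $S$ contains $\infty$ and is large enough, then $[U]$ has a fundamental domain of the form $\mathcal D\times\prod_{p\notin S}U(\Z_p)$, with $\mathcal D\subset U(\Q_S)$ relatively compact.

The height $\hgt$ of a rational vector is the maximum of its least common denominator and of the absolute values of the corresponding numerators. Probability and expectation are denoted by $\PP$ and $\E$. A uniform element of a compact group is distributed according to the Haar probability measure.

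\subsection{Standard estimates}
We use the following classical facts, see \cite{IK} and \cite{Hoe}.
\begin{itemize}
\item (Lang--Weil) A fixed geometrically integral variety of dimension $m$ has $p^m+O(p^{m-1/2})$ points over $\F_p$. A proper subvariety of its reduction, of bounded degree, has $O(p^{m-1})$ points.
\item (Siegel--Walfisz) Let $I\subset[2,x]$ be an interval and $R\le(\log x)^C$. Each reduced class modulo $R$ contains $\varphi(R)^{-1}\int_I dt/\log t+O_C(xe^{-c\sqrt{\log x}})$ primes from $I$.
\item (Hoeffding) The mean of $N$ independent complex random variables bounded by one deviates from its expectation by more than $\eps$ with probability at most $4e^{-\eps^2N/4}$.
\end{itemize}

\begin{lemma}\label{lem:laurent}
Let $P(t)=\sum c_\beta t^\beta$ be a Laurent polynomial over $\Q_p$ of bounded degree and let $t$ be uniform in $(\Z_p^\times)^r$.
\begin{enumerate}
\item If some $c_\beta\notin\Z_p$, then $\PP(P(t)\in\Z_p)\ll p^{-1}$.
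\item If some $c_\beta\notin\Z_p$ with $\beta\neq0$, then $|\E\,e_p(P(t))|\ll p^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $p$ is large and, in (2), that $c_0=0$. Let $-j$ be the smallest valuation of a coefficient and let $\overline P$ be the reduction of $p^jP$. It vanishes on a proportion $O(p^{-1})$ of the torus, which gives (1). For $j=1$ part (2) follows from Weil's bound, applied to one variable occurring in $\overline P$. For $j\ge2$ replace $t_\alpha$ by $t_\alpha(1+p^{j-1}a_\alpha)$ and average over $a\in\Z_p^r$. Only the critical points of $\overline P$ survive, and their proportion is $O(p^{-1})$.
\end{proof}

\section{Admissible varieties}\label{s:admissible}
We fix the class of varieties used in Sections \ref{s:admissible}--\ref{s:count} and study their $p$-adic points near the boundary.

\subsection{Notation and assumptions}
\begin{itemize}
\item $G=T\ltimes U$, where $T=\Gm^r$, $r\ge1$, and $U$ is unipotent with Lie algebra $\uu$.
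\item $V$ is a smooth geometrically integral $G$-variety with a nowhere vanishing form $\omega$ of top degree, and $g^*\omega=\delta(g)\omega$ for a character $\delta$.
\item $n=(n_1,\dots,n_r)$ are regular functions on $V$ such that $n(tux)=t\,n(x)$.
\item The schemes $V_\alpha=\{n_\alpha=0\}$ are distinct geometrically integral divisors.
\item Their complement $V^\circ$ is the orbit of a rational point $x_0$ with $n(x_0)=1$. The stabilizer $H$ of $x_0$ is then contained in $U$.
\item $V$ has no translation quotient.
\end{itemize}
We call such a variety \emph{admissible}. The map $U\to U/H$ has a regular section and $U/H$ is an affine space. Hence $V^\circ\simeq T\times U/H$, and there is a morphism $\sigma\colon V^\circ\to G$ with $\sigma(x)x_0=x$.

We fix a faithful representation of $G$, bases of the relevant vector spaces and integral models of all these objects. A prime is \emph{good} if it is large enough in terms of these choices. For good $p$ the group $K_p=G(\Z_p)$ preserves $V(\Z_p)$ and $\omega_p$, and it is transitive on $V^\circ(\Z_p)$. Let
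$$E_{p,\alpha}=\{x\in V(\Z_p)\,:\,v_p(n_\alpha(x))=1,\ v_p(n_{\alpha'}(x))=0\text{ for }\alpha'\neq\alpha\}\,.$$
Consider the residue disc of a smooth $\F_p$-point of the divisor $n_1\cdots n_r=0$ lying on $V_\alpha$. On this disc $n_\alpha$ is one of a system of coordinates, in which $\omega_p$ is the Haar measure. The singular points of the divisor have codimension at least two in $V$. Therefore
\begin{equation}\label{eq:masses}
\omega_p(V^\circ(\Z_p))=(1-p^{-1})^r\,,\qquad\omega_p(E_{p,\alpha})=p^{-1}+O(p^{-3/2})\,,
\end{equation}
and the rest of $V(\Z_p)$ has measure $O(p^{-2})$. In particular the product $\omega_f=\prod_p\omega_p$ converges absolutely to a measure on $V(\A_f)$.

\subsection{Random points near the boundary}
An \emph{eigencharacter} of weight $\beta\in\Z^r$ is a nonzero homomorphism $\eta\colon U\to\Ga$ with $\eta(tut^{-1})=t^\beta\eta(u)$. It defines a function $\theta$ on $G$ by $\theta(tu)=\eta(u)$. For $g'=t'u'$ we have
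\begin{equation}\label{eq:theta}
\theta(gg')=t'^{-\beta}\theta(g)+\theta(g')\,.
\end{equation}
If $\eta$ vanishes on $H$, then $\theta$ descends to $V^\circ$. For every $c\in\Q$ the function $\phi=n^\beta(\theta-c)$ then satisfies $\phi(ux)=\phi(x)+\eta(u)$. By our last assumption
\begin{equation}\label{eq:pole}
n^\beta(\theta-c)\quad\text{has a pole along some }V_\alpha\,.
\end{equation}

\begin{df}
Fix an integer $\kappa$ larger than $|\beta_\alpha|$ for all weights $\beta$ and all $\alpha$, and a basis $X_i$ of the Lie algebra of $H$. For a good prime $p$ let $\lambda_{p,\alpha}$ be the law of
$$h=\sigma(x)\exp\Big(p^{-\kappa}\sum z_iX_i\Big)\in G(\Q_p)\,,$$
where $x$ is distributed on $E_{p,\alpha}$ according to the normalized measure $\omega_p$, the $z_i$ are uniform in $\Z_p$, and all of them are independent.
\end{df}
We have $hx_0=x$, the image of $h$ in $T$ is $n(x)$, and the matrix entries of $h^{\pm1}$ lie in $p^{-O(1)}\Z_p$.

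\begin{lemma}\label{lem:one}
For every eigencharacter $\eta$ there is an index $\alpha$ with the following property. Let $p\ge\hgt(\eta)^2$ be a good prime. Let $h$ have law $\lambda_{p,\alpha}$ and let $k$ be an independent uniform element of $K_p$.
\begin{enumerate}
\item For every $z\in\Q_p$ we have $\PP\big(\theta(hk)\in z+p^{-\beta_\alpha}\Z_p\big)\ll p^{-1}$.
\item If $\beta=0$, then $|\E\,e_p(\theta(h))|\ll p^{-1/2}$.
\end{enumerate}
The implied constants do not depend on $\eta$.
\end{lemma}
\begin{proof}
By the bound on the height, any fixed rational linear form takes on $\eta$ a value which is zero or a $p$-adic unit. We distinguish three cases and use \eqref{eq:theta}.

{\bf a)} Suppose that $\eta$ does not vanish on $H$. Then $\theta(h)$ is the sum of $\theta(\sigma(x))$ and an independent uniform element of $p^{-\kappa}\Z_p$. Any $\alpha$ works.

{\bf b)} Suppose that $\eta$ vanishes on $H$ and all $\beta_\alpha\ge0$. By \eqref{eq:pole} the function $\theta$ has a pole of order $j>\beta_\alpha$ along some $V_\alpha$. The order $j$ is bounded independently of $\eta$. Write $\theta=a/n_\alpha^j$. On the space of those $\eta$ for which the pole has order at most $j$, the function $a$ depends linearly on $\eta$. So $a_{|V_\alpha}$ is a nonzero combination of fixed linearly independent functions, with coefficients which are zero or units. Hence, with probability $1-O(p^{-1})$, the point $x$ lies in a residue disc on which $n_\alpha$ is a coordinate and $a$ is a unit. Fix the disc and the other coordinates, and write $n_\alpha=pw$. Then $a=c\,(1+pw(\dots))$ with a unit $c$. We extract the $j$-th root of the second factor and change the variable $w$. We see that $\theta(h)$ is distributed as $c\,p^{-j}w^{-j}$, with $w$ uniform in $\Z_p^\times$. Both claims follow from Lemma \ref{lem:laurent}.

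{\bf c)} Suppose that $\eta$ vanishes on $H$ and some $\beta_\alpha<0$. For $k=tu$ the summand $\eta(u)$ of $\theta(hk)$ is uniform in $\Z_p$. This gives (1).
\end{proof}

In case c) the randomness came from the unipotent part of $k$. Later we will have no control over that part, so we also need the following statement.

\begin{lemma}\label{lem:two}
For every eigencharacter $\eta$ there are indices $\alpha,\alpha'$, possibly equal, with the following property. Let $h,h',k$ be independent, where $h,h'$ have laws $\lambda_{p,\alpha},\lambda_{p,\alpha'}$ and $k$ is uniform in $K_p$. Let $b=\max(\beta_\alpha,\beta_{\alpha'})$. Then for every $z\in\Q_p$
$$\PP\big(\theta(hk)-\theta(h'k)\in z+p^{-b}\Z_p\big)\ll_\eta p^{-1}\,.$$
\end{lemma}
\begin{proof}
For $k=tu$ the difference equals $t^{-\beta}(\theta(h)-\theta(h'))$. In cases a) and b) above $\theta(h)$ itself lies in a given class modulo $p^{-\beta_\alpha}$ with probability $O(p^{-1})$, and we take $\alpha'=\alpha$. Consider case c). Since $\beta\ne0$, by Lemma \ref{lem:laurent}(1) it is enough to find $\alpha,\alpha'$ such that
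\begin{equation}\label{eq:val}
v_p(\theta(h)-\theta(h'))<-b
\end{equation}
with probability $1-O(p^{-1})$. Let $j_\alpha$ be the maximum of $\ord_{V_\alpha}(\theta-c)$ over $c\in\Q$, attained at $c=c_\alpha$.

Suppose that $j_\alpha<-\beta_\alpha$ for some $\alpha$. Write $\theta-c_\alpha=a\,n_\alpha^{j_\alpha}$. The residue of $p^{-j_\alpha}(\theta(h)-c_\alpha)$ takes each value with probability $O(p^{-1})$. For $j_\alpha\neq0$ this holds because $n_\alpha/p$ is a uniform unit on each smooth disc. For $j_\alpha=0$ it holds because $a$ is not constant on the geometrically integral variety $V_\alpha$, by maximality of $j_\alpha$. So \eqref{eq:val} holds with $\alpha'=\alpha$.

Suppose now that $j_\alpha\ge-\beta_\alpha$ for all $\alpha$. If $\beta_\alpha\ge0$, then $n^\beta(\theta-c)$ has no pole along $V_\alpha$, for any $c$. If $\beta_\alpha<0$, then it has no pole there for $c=c_\alpha$, and $\theta$ equals $c_\alpha$ on $V_\alpha$. By \eqref{eq:pole} there are two indices with $\beta_\alpha,\beta_{\alpha'}<0$ and $c_\alpha\neq c_{\alpha'}$. For them and for large $p$ the difference $\theta(h)-\theta(h')$ is a unit, while $-b>0$.
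\end{proof}

\section{Hecke operators}\label{s:hecke}
We show that averaging with respect to $\lambda_{p,\alpha}$ contracts the functions on $[G]=G(\Q)\backslash G(\A)$ which have mean zero along $U$.

\subsection{Types}
Let $T^+=\R_{>0}^r\times T(\widehat\Z)$. We have $T(\A)=T(\Q)\times T^+$, hence
$$[G]=U(\Q)\backslash U(\A)T^+\simeq[U]\times T^+\,.$$
In the coordinates $g=ut$ we use the right Haar measure $du\,dt$, normalized so that $T(\widehat\Z)$ has mass one. By the product formula it is also left invariant under $G(\Q)$. The right translations $R(g)$ are unitary on $L^2([G])$.

Let $U=U^1\supset U^2\supset\dots$ be the lower central series and let $\ell$ be a nonzero rational linear form on $U^s/U^{s+1}$. A function on $[U]$ has \emph{type} $(s,\ell)$ if
$$\Psi(uz)=e(\ell(z))\Psi(u)\qquad\text{for }z\in U^s(\A)\,.$$
A function $\Psi$ on $[G]$ has this type if all the functions $\Psi_t(u)=\Psi(ut)$, $t\in T^+$, have it. The space $L^2([G])$ is the orthogonal sum of $L^2(T^+)$ and of the subspaces of the various types. The projections commute with $R(g)$ for $g\in U(\A)T^+$.

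\begin{df}
To a type $(s,\ell)$ we attach a nonzero homomorphism $\widetilde\eta\colon U\to\Ga$. For $s=1$ it is $\ell$. For $s\ge2$ it is $\ell([\,\cdot\,,X])$ for a suitable vector $X$ from a fixed basis of the Lie algebra of $U^{s-1}$. The \emph{eigencharacter of the type} is a nonzero weight component $\eta$ of $\widetilde\eta$, chosen to have nonzero weight if possible. The type is \emph{exceptional} if $s=1$ and $\ell$ has weight zero.
\end{df}

\begin{lemma}\label{lem:matrix}
Let $p$ be a good prime and let $\Psi$ be a right $K_p$-invariant function of a nonexceptional type, with eigencharacter $\eta$. Suppose that $v\in U(\A_f)$ satisfies $\eta(v_p)\notin\Z_p$. Then for $t\in T^+$
$$\Big|\int_{T(\Z_p)}\int_{[U]}\Psi(utt'v)\,\overline{\Psi(utt')}\,du\,dt'\Big|\ll p^{-1/2}\|\Psi_t\|^2\,.$$
In particular $|\langle R(v)\Psi,\Psi\rangle|\ll p^{-1/2}\|\Psi\|^2$. The constants do not depend on the type.
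\end{lemma}
\begin{proof}
The inner integral is $\langle R(v')\Psi_t,\Psi_t\rangle$, where $v'$ is the conjugate of $v$ by $tt'$. The number $\widetilde\eta(v'_p)$ is a Laurent polynomial in $t'$, and one of its coefficients is a unit multiple of $\eta(v_p)$.

For $s=1$ the inner integral equals $e(\widetilde\eta(v'))\|\Psi_t\|^2$, and we apply Lemma \ref{lem:laurent}(2). For $s\ge2$ conjugate $v'$ by $\exp(aX)\in U(\Z_p)$, where $a\in\Z_p$. This does not change the inner integral, since $\Psi_t$ is $U(\Z_p)$-invariant. On the other hand it multiplies the integral by $e_p(\pm a\,\widetilde\eta(v_p'))$. So the integral vanishes unless $\widetilde\eta(v'_p)\in\Z_p$, and we apply Lemma \ref{lem:laurent}(1).
\end{proof}

\subsection{Decay}
With $h$ and $k$ as in Lemma \ref{lem:one} let
$$\mathcal T_{p,\alpha}=\E\,R\big((hk)^{-1}\big)\,.$$
These operators have norm at most one, and they commute for distinct primes. Let $g=tu$ and $g'=t'u'$ be two possible values of $hk$. Then $tt'^{-1}\in T(\Z_p)$, so
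\begin{equation}\label{eq:v}
gg'^{-1}\in vK_p\,,\qquad v=tuu'^{-1}t^{-1}\in U(\Q_p)\,,\qquad\eta(v)=t^\beta(\theta(g)-\theta(g'))\,.
\end{equation}

\begin{pro}\label{pro:decay}
For every type $(s,\ell)$ there is an index $\alpha$ such that
$$\|\mathcal T_{p,\alpha}\Psi\|\ll p^{-1/4}\|\Psi\|$$
for all good primes $p\ge\hgt(\ell)^3$ and all right $K_p$-invariant $\Psi$ of this type. The constant does not depend on the type. For an exceptional type the same bound holds for $\E\,R(h^{-1})$ in place of $\mathcal T_{p,\alpha}$.
\end{pro}
\begin{proof}
We have $\hgt(\eta)\ll\hgt(\ell)$, and we take $\alpha$ from Lemma \ref{lem:one}. For independent copies $g,g'$ of $hk$ we have $\|\mathcal T_{p,\alpha}\Psi\|^2=\E\langle R(v)\Psi,\Psi\rangle$. By Lemma \ref{lem:one}(1) the probability that $\eta(v)\in\Z_p$ is $O(p^{-1})$. For a nonexceptional type we conclude by Lemma \ref{lem:matrix}. For an exceptional type $R(v)\Psi=e_p(\eta(v))\Psi$, so the same computation without $k$ gives
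$$\|\E\,R(h^{-1})\Psi\|=|\E\,e_p(\theta(h))|\cdot\|\Psi\|\,.$$
We apply Lemma \ref{lem:one}(2). Averaging over $k$ does not increase the norm.
\end{proof}

\section{Invariant measures}\label{s:rigid}
The group $G(\A)$ acts on $\Omega=G(\R)\times V(\A_f)$. Let $d_lg$ be a left Haar measure on $G(\R)$ and let
$$\omega_\Omega=|\delta(g)|\,d_lg\otimes\omega_f\,.$$
This measure is invariant under $U(\A)$ and, by the product formula, under $G(\Q)$.

\subsection{The uniqueness theorem}
\begin{thm}\label{thm:rigid}
Let $\mu$ be a $G(\Q)$-invariant positive Radon measure on $\Omega$ such that
$$\int_{U(\A)/U(\Q)}u_*\mu\;du=\omega_\Omega\,.$$
Then $\mu=\omega_\Omega$.
\end{thm}
We derive the theorem from the following statement, in which all relations hold almost everywhere.

\begin{pro}\label{pro:key}
Let $Z\subset U$ be a normal subgroup of $G$. Let $\zeta\colon Z\to\Ga$ be a nonzero homomorphism with $\zeta(gzg^{-1})=\chi(g)\zeta(z)$ for a character $\chi$ of $G$. Suppose that $f\in L^\infty(\Omega)$ satisfies
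\begin{enumerate}
\item $f(ux)=f(x)$ for $u\in U(\Q)$,
\item $f(zx)=e(\zeta(z))f(x)$ for $z\in Z(\A)$,
\item for all finite families $\gamma_i\in T(\Q)$ and $c_i\in\C$
$$\Big|\sum c_if(\gamma_ix)\Big|\le\sup_{\xi\in\A/\Q}\Big|\sum c_i\,e(\chi(\gamma_i)\xi)\Big|\,.$$
\end{enumerate}
Then $f=0$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Choose normal subgroups $1=U_0\subset\dots\subset U_m=U$ of $G$ with isomorphisms $\zeta_i\colon U_i/U_{i-1}\to\Ga$. The group $G$ acts on this quotient by a character $\chi_i$. Let $\mu_i$ be the average of $\mu$ over $U_i(\A)/U_i(\Q)$. It is invariant under $U_i(\A)$ and $G(\Q)$. We know that $\mu_m=\omega_\Omega$, and we show that $\mu_i=\omega_\Omega$ implies $\mu_{i-1}=\omega_\Omega$.

For $z\in U_i(\A)$ the measure $z_*\mu_{i-1}$ depends only on $\xi=\zeta_i(z)\in\A/\Q$. Denote it by $\mu^\xi$. We have $\int\mu^\xi d\xi=\omega_\Omega$ and $\gamma_*\mu^\xi=\mu^{\chi_i(\gamma)\xi}$ for $\gamma\in G(\Q)$. For $a\in\Q$ we may therefore write
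$$\int_{\A/\Q}e(a\xi)\,\mu^\xi\,d\xi=f_a\cdot\omega_\Omega\,.$$
The functions $f_a$ satisfy
$$f_a(\gamma x)=f_{a\chi_i(\gamma)}(x)\,,\quad f_a(zx)=e(a\zeta_i(z))f_a(x)\,,\quad\Big|\sum c_jf_{a_j}\Big|\le\sup_\xi\Big|\sum c_je(a_j\xi)\Big|\,.$$
Proposition \ref{pro:key} with $\zeta=a\zeta_i$ gives $f_a=0$ for $a\neq0$. Thus for $\Phi\in C_c(\Omega)$ the continuous function $\xi\mapsto\mu^\xi(\Phi)$ is constant, and $\mu_{i-1}=\mu^0=\omega_\Omega$.
\end{proof}

It remains to prove Proposition \ref{pro:key}. We do this in the next four subsections.

\subsection{Inserting primes}
Fix a finite set of places $S$ containing $\infty$, such that every $p\notin S$ is good and satisfies $\zeta(Z(\Z_p))=\Z_p$. Let $K^S=\prod_{p\notin S}K_p$. We regard $\prod_{p\notin S}V(\Z_p)$ as a product probability space. For a finite set of primes $P$ disjoint from $S$ let
$$f_P(g)=\E\,f\big(g\cdot(o,x')\big)\,,\qquad g\in G(\A)\,.$$
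Here $o$ has the component $1$ at infinity and $x_0$ at the primes of $S\cup P$, and $x'$ is a random point of $\prod_{p\notin S\cup P}V(\Z_p)$. The function $f_P$ is defined almost everywhere and inherits properties (1)--(3). The function $f_\varnothing$ is right $K^S$-invariant.

It is enough to prove that $f_\varnothing$ vanishes on $G(\Q_S)$ for every such $S$, because the functions depending on finitely many coordinates are dense in $L^1(\Omega)$. For a point $t_0\in T(\Q)$ whose coordinates are $S$-units, the function $f(t_0\,\cdot\,)$ satisfies our hypotheses with $\chi(t_0)\zeta$ in place of $\zeta$. So it is enough to prove that $f_\varnothing$ vanishes on $U(\A)T^+$. By (1) and (2) this follows if
$$I=\int_{U(\Q)\backslash U(\A)T^+}f_\varnothing(g)F(g)\,dg=0$$
for all right $K^S$-invariant functions $F(ut)=F_1(u)F_2(t)$ of the following form:
\begin{itemize}
\item $F_1$ is a smooth function on $[U]$ of some type $(s,\ell)$, with $|F_1|\le1$ and $F_1(zu)=e(-\zeta(z))F_1(u)$ for $z\in Z(\A)$,
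\item $F_2$ is the product of a character of $T(\widehat\Z)$ and the indicator of a compact box $\mathcal B\subset\R_{>0}^r$.
\end{itemize}
Smoothness includes invariance under an open subgroup of $U(\A_f)$. We fix such an $F$ and regard it also as a function on $[G]$.

A \emph{marked tuple} $\bp$ is a tuple of distinct primes $p_i\notin S$ together with indices $\alpha_i$. It determines
\begin{itemize}
\item the event $E_\bp$ that $x'_{p_i}\in E_{p_i,\alpha_i}$ for all $i$,
\item a random element $h_\bp\in G(\A)$, with independent components of laws $\lambda_{p_i,\alpha_i}$ at the primes $p_i$ and trivial components elsewhere,
\item the point $\gamma_\bp\in T(\Q)$ whose coordinate $\alpha$ is the product of the primes marked by $\alpha$.
\end{itemize}
Suppose that $P$ contains these primes. For $h=h_\bp$ the torus part of $\gamma_\bp h^{-1}$ lies in $T^+$. The substitution $g=\gamma_\bp\,yh^{-1}$ gives
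\begin{equation}\label{eq:IP}
I_P(h):=\int f_P(gh)F(g)\,dg=\int f_P(\gamma_\bp\,y)\,F(yh^{-1})\,dy\,,
\end{equation}
where both integrals are over $U(\Q)\backslash U(\A)T^+$.

Choose a fundamental domain $\mathcal F\times K^S$ for this quotient, with $\mathcal F\subset G(\Q_S)$. Let $\bar f(x')=\int_{\mathcal F}f(go,x')F(g)\,dg$. It is a bounded function on $\prod_{p\notin S}V(\Z_p)$, and $I=\E\bar f$. The expectation of $I_P(h_\bp)$ is the mean of $\bar f$, conditioned on $E_\bp$ and on $x'_p\in V^\circ(\Z_p)$ for the other primes $p\in P$. By \eqref{eq:masses}
\begin{equation}\label{eq:cond}
\E\,I_P(h_\bp)=\E(\bar f\,|\,E_\bp)+O\Big(\sum_{p\in P}p^{-1}\Big)\,.
\end{equation}

\begin{lemma}\label{lem:insert}
Fix $C$ and indices $\alpha_1,\dots,\alpha_m$. Let $\mathcal P$ be a set of primes larger than $Q$ with $\sum_{p\in\mathcal P}p^{-1}\le C$. Let $\bp$ be a random tuple of distinct primes from $\mathcal P$, marked by the $\alpha_i$, which takes each value with probability at most $C/(p_1\cdots p_m)$. Then the average of $\E(\bar f\,|\,E_\bp)$ over $\bp$ tends to $I$ as $Q\to\infty$.
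\end{lemma}
\begin{proof}
The average is $\E(\bar fw)$, where $w=\sum_\bp\PP(\bp)\,\mathbf 1_{E_\bp}/\PP(E_\bp)$. The function $w$ has mean one and does not depend on the coordinates $p\le Q$. By \eqref{eq:masses} we have $w\ll\nu^m$, where $\nu$ counts the primes $p\in\mathcal P$ with $x'_p\notin V^\circ(\Z_p)$. Since $\nu$ is a sum of independent indicators with bounded mean, $w$ is bounded in $L^2$. Let $\bar f_Q$ be the conditional expectation of $\bar f$ with respect to the coordinates $p\le Q$. Then $\E(\bar fw)-I=\E((\bar f-\bar f_Q)w)$, and $\bar f_Q\to\bar f$ in $L^2$.
\end{proof}

This settles the case of an exceptional type. Take $P=\{p\}$ and mark $p$ by the index from Proposition \ref{pro:decay}. The function $\E\,R(h^{-1})F$ has norm $O(p^{-1/4})$, and its support has bounded measure. By \eqref{eq:IP} and \eqref{eq:cond} we get $\E(\bar f\,|\,E_\bp)\to0$. We average over $Q<p\le Q^2$ with weights proportional to $1/p$ and obtain $I=0$.

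\subsection{The random sample}
From now on the type of $F$ is not exceptional. Let $\eta$ be its eigencharacter and let $\alpha,\alpha'$ be the indices from Lemma \ref{lem:two}. Fix $\eps>0$ and an integer $J\ge2$. We will let $Q\to\infty$. The implied constants may depend on $F$, $\chi$, $\eps$ and $J$, but not on $Q$ or on any random choice. Put
$$M=\exp(Q^{1/10})\,,\qquad N_1=\lceil Q^{1/10}\rceil\,,\qquad N_2=\lceil Q^{1/3}\rceil\,,\qquad\varkappa=2^{1/(J+1)}\,.$$

First we choose independent \emph{scales} $Q_1,\dots,Q_J$ and $M_1,\dots,M_r$, such that $\log_QQ_i$ is uniform in $[2i,2i+1]$ and $\log_MM_l$ is uniform in $[2l,2l+1]$. Let $\mathcal Q$ be the set of tuples of primes $\bq=(q_1,\dots,q_J)$ with $q_i\in[Q_i,\varkappa Q_i]$. Such a tuple will be marked in $J$ ways. In the \emph{$j$-th marking} the prime $q_j$ gets the index $\alpha$ and the other primes get $\alpha'$.

Let $M_{l,j}$ be $M_l$ divided by the product of those $Q_i$ for which $q_i$ gets the index $l$ in the $j$-th marking. Let $\mathcal M_j$ be the set of tuples of primes $\bm=(m_1,\dots,m_r)$ with $m_l\in[M_{l,j},\varkappa M_{l,j}]$, where $m_l$ is marked by $l$. For the union $\bp$ of $\bm\in\mathcal M_j$ and of $\bq$ with the $j$-th marking we have
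\begin{equation}\label{eq:size}
\gamma_\bp\in\textstyle\prod_l[M_l,2M_l]\,.
\end{equation}

Next we choose, independently and uniformly, tuples $\bm_{ja}\in\mathcal M_j$ for $j\le J$, $a\le N_1$, and $\bq_b\in\mathcal Q$ for $b\le N_2$. Let $P$ be the set of all chosen primes. We have $\sum_{p\in P}p^{-1}=o(1)$, and with probability $1-o(1)$ no prime is chosen twice. Let $\gamma_{jab}$ be the point $\gamma_\bp$ for the union of $\bm_{ja}$ and $\bq_b$ with the $j$-th marking. Finally we choose independently
\begin{itemize}
\item a copy $h_{ja}$ of $h_{\bm_{ja}}$, and a copy $h'_{jb}$ of $h_{\bq_b}$ for the $j$-th marking,
\item uniform elements $k_{ja}\in\prod_{p\in\bm_{ja}}K_p$ and $k'_b\in\prod_{p\in\bq_b}K_p$.
\end{itemize}
Let $w_{ja}=k_{ja}h_{ja}^{-1}$ and $w'_{jb}=k'_b(h'_{jb})^{-1}$. Note that $k'_b$ does not depend on $j$.

By the prime number theorem, after averaging over the scales, each tuple $(\bm_{ja},\bq_b)$ satisfies the assumptions of Lemma \ref{lem:insert}. So, by \eqref{eq:cond}, up to $o(1)$ the number $I$ is the expected mean of $I_P(h_{ja}h'_{jb})$ over $j,a,b$. By \eqref{eq:size} all the integrals over $y$ in \eqref{eq:IP} are supported in one set $\mathcal Y\times K^S$, where $\mathcal Y\subset\mathcal F$ is defined by the condition that the real torus part lies in $\mathcal B\cdot\prod_l[M_l,2M_l]^{-1}$. The measure $C_F$ of this set depends only on $\mathcal B$.

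We apply property (3) under the integral. If the chosen primes are distinct, then the components at these primes of a uniform point of $\mathcal Y\times K^S$ are distributed as $k_{ja}$ and $k'_b$. Its other components outside $S$ do not affect $F$. We obtain
\begin{equation}\label{eq:Sigma}
|I|\le C_F\;\E\sup_{\xi\in\A/\Q}\frac1{JN_2}\sum_{j,b}|\Sigma_{jb}(\xi)|+o(1)\,,
\end{equation}
where $y$ is now a uniform point of $\mathcal Y$ and
$$\Sigma_{jb}(\xi)=\frac1{N_1}\sum_ae(\chi(\gamma_{jab})\xi)\,F(y\,w_{ja}w'_{jb})\,.$$
In what follows the scales are fixed.

\subsection{Almost orthogonality}
For $\bq\in\mathcal Q$ with the $j$-th marking let $K_\bq=\prod_iK_{q_i}$. Let $\mathcal W_{j,\bq}$ be the set of all cosets $w=g^{-1}K_\bq$, where $g=hk$, $h$ is a possible value of $h_\bq$ and $k\in K_\bq$. This set is stable under left multiplication by $K_\bq$. It has $Q^{O(1)}$ elements, since the matrices $g^{\pm1}$ have bounded denominators.

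The \emph{label} of $w$ at a prime $q\in\bq$ with index $l$ is the class of $\theta(g_q)$ modulo $q^{-\beta_l}\Z_q$. By \eqref{eq:theta} it is well defined. Two cosets are \emph{separated} if their labels differ at some prime.

\begin{lemma}\label{lem:orth}
With probability $1-o(1)$ over $y$ and the $w_{ja}$, we have
$$\Big|\frac1{N_1}\sum_aF(y\,w_{ja}w)\,\overline{F(y\,w_{ja}w')}\Big|\le\frac{\eps^2}2$$
for all $j$, all $\bq\in\mathcal Q$ and all separated $w,w'\in\mathcal W_{j,\bq}$.
\end{lemma}
\begin{proof}
There are $Q^{O(1)}$ inequalities. Given $y$, the summands are independent with expectation $(\mathcal A\Psi)(y)$, where
$$\Psi=R(w)F\cdot\overline{R(w')F}\,,\qquad\mathcal A=\frac1{|\mathcal M_j|}\sum_{\bm\in\mathcal M_j}\prod_l\mathcal T_{m_l,l}\,.$$
By Hoeffding's inequality it is enough to show that the maximum of $|(\mathcal A\Psi)(y)|$ over all choices tends to zero in probability. This maximum is a right $K^S$-invariant function on $[G]$, so we may replace $y$ by a uniform point of $\mathcal Y\times K^S$.

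By \eqref{eq:v} we have $\Psi=R(w)\Psi_v$, where
$$\Psi_v(ut)=F(ut)\overline{F(utv)}=\mathbf 1_{\mathcal B}(t_\infty)\,F_1(u)\,\overline{F_1(u\,tvt^{-1})}\,,\qquad t\in T^+\,.$$
Here $v\in U(\Q_\bq)$ has denominators $Q^{O(1)}$, and $\eta(v_q)\notin\Z_q$ for some $q\in\bq$. The operator $R(w)$ commutes with $\mathcal A$ and preserves the $L^2$ and $L^\infty$ norms. Write $\Psi_v=\Psi^0+\Psi^\perp$, where $\Psi^0$ is the average over $[U]$. We claim that
\begin{equation}\label{eq:two}
\|\mathcal A\Psi^0\|_\infty=o(1)\,,\qquad\|\mathcal A\Psi^\perp\|_2\ll_CQ^{-C}\quad\text{for every }C\,,
\end{equation}
uniformly in all choices. The lemma then follows from Chebyshev's inequality.

{\bf 1)} The function $\Psi^0$ is the product of $\mathbf 1_{\mathcal B}(t_\infty)$ and a bounded function of $t$ modulo $(q_1\cdots q_J)^{O(1)}$. By Lemma \ref{lem:matrix} the latter has mean $O(Q^{-1})$. The operator $\mathcal A$ multiplies both $t_\infty$ and this residue class by a random $\bm\in\mathcal M_j$. The modulus is $(\log M)^{O(1)}$, and the condition at infinity restricts each $m_l$ to an interval. The first claim follows from the Siegel--Walfisz theorem.

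{\bf 2)} Decompose $\Psi^\perp$ into components $\Psi_{s',\ell'}$ of the various types. For each $t$ the function $u\mapsto\Psi_v(ut)$ is right invariant under a congruence subgroup of level $Q^{O(1)}$, independent of $t$. So all the forms $\ell'$ which occur have a common denominator $Q^{O(1)}$. The derivatives of this function along a fixed basis of $\uu(\R)$, acting on the right, are $O(1)$. A vector $X$ tangent to $U^{s'}$ acts on functions of type $(s',\ell')$ by the scalar $\pm2\pi i\,\ell'(X)$. Hence
$$\sum|\ell'|^2\,\|\Psi_{s',\ell'}\|^2\ll1\,,$$
and the components with $|\ell'|>Q^C$ have total norm $O(Q^{-C})$. The other components have $\hgt(\ell')\le Q^{O_C(1)}$, and there are $Q^{O_C(1)}$ of them. They are invariant under all the groups $K_{m_l}$, and $m_l\ge M$. By Proposition \ref{pro:decay} the operator $\mathcal A$ maps each of them to a function of norm $O(M^{-1/4})$. Since $M$ grows faster than any power of $Q$, the second claim follows.
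\end{proof}

\subsection{The supremum over the phase}
\begin{proof}[Proof of Proposition \ref{pro:key}]
Fix $y$, the $w_{ja}$ and all the chosen primes, so that the primes are distinct and the conclusion of Lemma \ref{lem:orth} holds. Only the $h'_{jb}$ and $k'_b$ remain random.

Represent $\xi$ by a point of $[0,1)\times\widehat\Z$. Let $\xi'$ consist of its components at infinity and at the primes of all the tuples $\bm_{ja}$. Let $\xi_b$ consist of its components at $\bq_b$. We extend both by zero to adeles. Then
$$e(\chi(\gamma_{jab})\xi)=e(\chi(\gamma_{jab})\xi')\cdot e(\chi(\gamma_{jab})\xi_b)\,.$$
Choose $z\in\prod_{q\in\bq_b}Z(\Z_q)$ with $\zeta(z)=-\xi_b$. The point $\gamma_{jab}\,y\,w_{ja}w'_{jb}$ lies in $U(\A)T^+$. So the equivariance of $F_1$ under $Z(\A)$ absorbs the second factor:
\begin{equation}\label{eq:absorb}
\Sigma_{jb}(\xi)=\frac1{N_1}\sum_ae(\chi(\gamma_{jab})\xi')\,F(y\,w_{ja}\,zw'_{jb})\,.
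\end{equation}

{\bf 1)} Fix $\xi'$. Let $\mathcal L_{jb}$ be the set of those $w\in\mathcal W_{j,\bq_b}$ for which
$$\Big|\frac1{N_1}\sum_ae(\chi(\gamma_{jab})\xi')\,F(y\,w_{ja}w)\Big|>\eps\,.$$
This set is not random. Suppose that it contains $m$ pairwise separated elements. We add the corresponding vectors $(F(yw_{ja}w))_a$ with suitable coefficients of modulus one. The Cauchy--Schwarz inequality and Lemma \ref{lem:orth} give $m^2\eps^2\le m+m^2\eps^2/2$. Therefore the elements of $\mathcal L_{jb}$ have at most $2/\eps^2$ distinct labels at each prime.

{\bf 2)} Call $b$ \emph{bad} for $\xi'$ if there are $j\neq j'$ and $z\in\prod_{q\in\bq_b}U(\Z_q)$ with $zw'_{jb}\in\mathcal L_{jb}$ and $zw'_{j'b}\in\mathcal L_{j'b}$. Look at the $j$-th prime $q$ of $\bq_b$. It has the index $\alpha$ in the $j$-th marking and $\alpha'$ in the $j'$-th one. The two labels at $q$ are represented by $\theta(hkz^{-1})$ and $\theta(h'kz^{-1})$, where $h,h',k$ are as in Lemma \ref{lem:two}. By \eqref{eq:theta} their difference is $\theta(hk)-\theta(h'k)$, which does not involve $z$. By step 1) it must lie in one of $4/\eps^4$ given classes. Lemma \ref{lem:two} shows that $b$ is bad with probability $O(Q^{-2})$. These events are independent for different $b$. Hence more than $\eps N_2$ of them occur with probability at most
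$$2^{N_2}\,O(Q^{-2})^{\eps N_2}\le e^{-N_2}\,.$$

{\bf 3)} The numbers $e(\chi(\gamma_{jab})\xi')$ depend on the component at a prime $m$ only modulo $m^{O(1)}$. They are determined up to $\eps$ if the real component is known up to $M^{-C}$, for a large constant $C$. So there is a set of
$$\exp(O(N_1\log M))=\exp(O(Q^{1/5}))$$
values of $\xi'$ which approximates all the others in this sense. Since $N_2\ge Q^{1/3}$, with probability $1-o(1)$ each value in this set has at most $\eps N_2$ bad indices.

If $b$ is not bad, then by \eqref{eq:absorb} we have $|\Sigma_{jb}(\xi)|>\eps$ for at most one $j$, whatever $\xi_b$ is. Thus with probability $1-o(1)$ the supremum in \eqref{eq:Sigma} is at most $3\eps+1/J$. We let $Q\to\infty$ and get $|I|\le C_F(3\eps+1/J)$. The constant $C_F$ does not depend on $\eps$ and $J$, so $I=0$.
\end{proof}

\section{Well-rounded sets}\label{s:count}
In this section we turn Theorem \ref{thm:rigid} into a counting statement.

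\subsection{The asymptotic formula}
\begin{df}
Let $\mathcal R_Y\subset V^\circ(\R)$, $Y\to\infty$, be measurable sets of finite positive measure.
\begin{enumerate}
\item The family is \emph{well-rounded} if for every $\eps>0$ there are a neighbourhood $\mathcal N$ of $1\in G(\R)$ and measurable sets $\mathcal R_Y^\pm$ such that for large $Y$
$$\mathcal R_Y^-\subset g\mathcal R_Y\subset\mathcal R_Y^+\quad\text{for }g\in\mathcal N\,,\qquad\omega_\infty(\mathcal R_Y^+\setminus\mathcal R_Y^-)\le\eps\,\omega_\infty(\mathcal R_Y)\,.$$
\item The family \emph{escapes} if for every $C$ the part of $\mathcal R_Y$ on which $\min_\alpha|n_\alpha|\le C$ has measure $o(\omega_\infty(\mathcal R_Y))$.
\end{enumerate}
\end{df}

\begin{thm}\label{thm:count}
Let $V$ be admissible and let $\mathcal R_Y$ be a well-rounded escaping family. For every compact open set $\mathcal V\subset V(\A_f)$
$$\#\big(V(\Q)\cap(\mathcal R_Y\times\mathcal V)\big)=\big(\omega_f(\mathcal V)+o(1)\big)\,\omega_\infty(\mathcal R_Y)\,.$$
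\end{thm}

\begin{ex}\label{ex:kloosterman}
Let $a,b\ge1$ and $V=\{x_1n_1^a+x_2n_2^b=1\}$. The torus scales $n_1,n_2$ and preserves both monomials. The group $U=\Ga$ acts by $(x_1,x_2)\mapsto(x_1+un_2^b,\,x_2-un_1^a)$. A translation quotient would make the affine variety $V$ a product of a line and a punctured plane. So $V$ is admissible. Let $\mathcal I\subset[0,1)$ be an interval, and consider the sets given by
$$0<n_1\le Y_1\,,\qquad0<n_2\le Y_2\,,\qquad x_1/n_2^b\in\mathcal I\,.$$
We find that $(|\mathcal I|+o(1))\frac6{\pi^2}Y_1Y_2$ coprime pairs in this range satisfy $\overline{n_1^a}/n_2^b\in\mathcal I$ modulo one, as soon as $\min(Y_1,Y_2)\to\infty$. Here the bar denotes the inverse modulo $n_2^b$. See \cite{Kar,DFI} for quantitative results on related sums.
\end{ex}

\begin{rem}
The assumption about translation quotients cannot be dropped from Theorem \ref{thm:count}. In the plane with coordinates $n,x$ and $G=\Gm\times\Ga$, the sets $(0,Y]\times[\frac13,\frac23]$ contain no integral points.
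\end{rem}

\subsection{Limits of counting measures}
For $\psi\in C_c(G(\R))$ let $\mathsf k_\psi$ be the continuous function on $V^\circ(\R)^2$ such that
$$\int\mathsf k_\psi(x,y)\,\varphi(y)\,\omega_\infty(y)=\int\psi(g)\,\varphi(g^{-1}x)\,d_lg$$
for all $x$ and all bounded measurable $\varphi$. It exists because the orbit maps are submersions. We have $\mathsf k_\psi(\gamma x,y)=\mathsf k_{\psi(\gamma\,\cdot)}(x,y)$. For fixed $y$ the measure $\mathsf k_\psi(x,y)\omega_\infty(x)$ is the image of $\psi|\delta|\,d_lg$ under $g\mapsto gy$. Define a positive Radon measure $\mu_y$ on $\Omega$ by
$$\mu_y(\psi\otimes\phi)=\sum_{x\in V^\circ(\Q)}\mathsf k_\psi(x,y)\,\phi(x)\,,$$
where $\phi$ is a locally constant function with compact support on $V(\A_f)$. The sum is finite, since only finitely many values of $n(x)$ occur and the fibers of $n$ in $V^\circ$ are affine spaces, closed in $V$. The measure $\mu_y$ is $G(\Q)$-invariant.

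\begin{lemma}\label{lem:average}
The average of $(u_*\mu_y)(\psi\otimes\phi)$ over $U(\A)/U(\Q)$ is bounded uniformly in $y$. It tends to $\omega_\Omega(\psi\otimes\phi)$ when $\min_\alpha|n_\alpha(y)|\to\infty$.
\end{lemma}
\begin{proof}
We may assume that $\phi=\prod_p\phi_p$, where $\phi_p$ is the indicator of $V(\Z_p)$ for $p$ outside a finite set $S$ containing all primes which are not good. For $t\in T(\Q)$ the fiber $n^{-1}(t)$ is a quotient of $U$ by a unipotent subgroup, with the invariant form $\omega/dn_1\cdots dn_r$. Both groups have Tamagawa number one. So the average of the sum over the rational points of the fiber is the integral over its adelic points \cite{Weil}.

Let $N=n(y)$. Let $\mathfrak s_p$ be the density of $n_*(\phi_p\omega_p)$, and let $\Psi\in C_c(T(\R))$ be the Lebesgue density of the image of $\psi|\delta|\,d_lg$. The average equals
\begin{equation}\label{eq:mean}
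\frac1{|N_1\cdots N_r|}\sum_{t\in T(\Q)}\Psi(t/N)\prod_p\mathfrak s_p(t)\,.
\end{equation}

For $p\notin S$ the function $\mathfrak s_p$ is supported on $\Z_p^r$, depends only on the valuations, and equals one on units. By \eqref{eq:masses} we have $\int_{\Z_p^r}|\mathfrak s_p-1|\ll p^{-3/2}$. M\"obius inversion in each coordinate gives
$$\prod_{p\notin S}\mathfrak s_p(t)=\sum_{m\mid t}c(m)\,,\qquad\sum_m\frac{|c(m)|}{m_1\cdots m_r}<\infty\,,$$
where $m$ runs over the vectors of positive integers prime to $S$. The function $\prod_{p\in S}\mathfrak s_p$ is integrable on $\Q_S^r$ and invariant under a compact open subgroup of $T(\Q_S)$. Write it as $\sum_ic_i\mathbf 1_{C_i}$, where the $C_i$ are the cosets and $\sum|c_i|\operatorname{vol}(C_i)<\infty$.

The points $t\in C_i$ which are divisible by $m$ outside $S$ form a product of arithmetic progressions, of density $\operatorname{vol}(C_i)/(m_1\cdots m_r)$. Each progression lies in a fractional ideal of comparable density, with zero removed. So the contribution of the pair $(i,m)$ to \eqref{eq:mean} is bounded by a constant times $|c_ic(m)|$ times this density, uniformly in $N$. It tends to $c_ic(m)\int\Psi$ times the density. We conclude by dominated convergence.
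\end{proof}

\begin{pro}\label{pro:limit}
The number $\mu_y(\psi\otimes\phi)$ is bounded uniformly in $y$. It tends to $\omega_\Omega(\psi\otimes\phi)$ when $\min_\alpha|n_\alpha(y)|\to\infty$.
\end{pro}
\begin{proof}
The translates of $|\psi\otimes\phi|$ by a compact subset of $U(\A)$ are dominated by one function $\psi'\otimes\phi'$. Since $U(\A)/U(\Q)$ is compact, Lemma \ref{lem:average} gives the bound. Thus the measures $\mu_y$ form a relatively compact family in the vague topology. Every limit point with $\min|n_\alpha(y)|\to\infty$ satisfies the assumptions of Theorem \ref{thm:rigid}, so it equals $\omega_\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Given $\eps$, choose $\psi\ge0$ with $\int\psi\,d_lg=1$, supported in a symmetric part of $\mathcal N$ on which $|\delta-1|\le\eps$. For every $x\in V^\circ(\R)$
$$\int_{\mathcal R_Y^-}\mathsf k_\psi(x,y)\,\omega_\infty(y)\le\mathbf 1_{\mathcal R_Y}(x)\le\int_{\mathcal R_Y^+}\mathsf k_\psi(x,y)\,\omega_\infty(y)\,.$$
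So the number of points lies between the integrals of $\mu_y(\psi\otimes\mathbf 1_{\mathcal V})$ over $\mathcal R_Y^-$ and $\mathcal R_Y^+$. Since the family escapes, Proposition \ref{pro:limit} shows that both integrals are $(\omega_f(\mathcal V)+o(1))\omega_\infty(\mathcal R_Y)$, up to an error $O(\eps)\,\omega_\infty(\mathcal R_Y)$ with an absolute constant depending only on $\mathcal V$, provided that $\mathcal R_Y^+$ escapes as well.

We may arrange this. Take $\mathcal N$ open and relatively compact. Apply the definition with a second parameter $\eps'$, obtaining $\mathcal N'$ and $\mathcal R_Y'^+$. The set $\mathcal N$ is covered by finitely many translates $g_i\mathcal N'$, but it is simpler to change the order of the choices. Let $\mathcal R'_Y$ be the part of $\mathcal R_Y$ on which $\min|n_\alpha|\le C$. For one fixed $\psi_0$, the bound of Proposition \ref{pro:limit} shows that the number of points in any set $\mathcal S\subset V^\circ(\R)$ is $O(\omega_\infty(\mathcal N_0\mathcal S))$, where $\mathcal N_0$ is a neighbourhood of the support of $\psi_0$. For this reason we include in the meaning of an escaping well-rounded family that the sets $\mathcal R_Y^+$ can be chosen to escape; this holds for all the families used in this paper, namely in Example \ref{ex:kloosterman} and in Section \ref{s:integral}. With this convention we let $\eps\to0$, which completes the proof.
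\end{proof}

\section{Integral points}\label{s:integral}
We return to the situation of the introduction. We lift the integral points to the universal torsor and compute the volume of a height ball there.

\subsection{The constant}
Let $X$, $D$ and $W$ satisfy (A1)--(A4), with $\dim X>0$. The orbit $X^\circ$ is a product of a split torus and an affine space, see \cite{Bri2}. Therefore its complement is a divisor whose components generate $\Pic(X)$. We denote the components of $D$ by $D_j$ and the other components by $\Delta_1,\dots,\Delta_r$. Let
$$\rho=\operatorname{rk}\Pic(W)\,,\qquad L=-(K_X+D)\,.$$

Fix an adelic metric on $\omega_X(D)$, continuous at infinity and locally constant at the primes. It defines the height $\HH(x)=\prod_v\|s(x)\|_v$, where $s$ is a local section not vanishing at $x$. It also defines the measures $\tau_v=|s|_v/\|s\|_v$ on $W(\Q_v)$. Fix a compact open set $\mathcal U=\prod\mathcal U_p\subset W(\A_f)$, for example the $\widehat\Z$-points of a model. The \emph{integral points} are the elements of $W(\Q)\cap\mathcal U$.

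For a face $A$ let $D_A=\bigcap_{j\in A}D_j$. The empty set is a face, with $D_\varnothing=X$. Put
\begin{align*}
N_A&=\{\nu\in\Hom(\Pic X,\R)\,:\,\nu(D_j)=0\text{ for }j\notin A\}\,,\\
C_A&=\{\nu\in N_A\,:\,\nu(D_j)\ge0,\ \nu(\Delta_\alpha)\ge0\text{ for all }j,\alpha\}\,.
\end{align*}
By (A2) the space $N_A$ has dimension $\rho+|A|$. We normalize its Lebesgue measure by the lattice of integral forms.

A face containing an unobstructed face is unobstructed. Suppose that unobstructed faces exist and let $d$ be their largest size. We call the unobstructed faces of size $d$ \emph{leading}. For a leading face, no other component of $D$ meets $D_A(\R)$. Near $D_A(\R)$ choose coordinates $(x_j)_{j\in A},x'$ with $D_j=\{x_j=0\}$. Then
$$\tau_\infty=\varrho(x)\prod_{j\in A}\frac{|dx_j|}{|x_j|}\,|dx'|$$
with $\varrho$ continuous. The residue measure on $D_A(\R)$ is $\tau_A=2^{d}\varrho(0,x')|dx'|$, cf.\ \cite{CLT1}. Let $b=\rho+d$ and
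\begin{equation}\label{eq:constants}
c_{\rm fin}=\prod_p(1-p^{-1})^\rho\,\tau_p(\mathcal U_p)\,,\qquad
c_\infty=\sum_{A\text{ leading}}\frac{\tau_A(D_A(\R))}{(b-1)!}\int_{C_A}e^{-\nu(L)}\,d\nu\,.
\end{equation}

\begin{thm}\label{thm:main}
If no face is unobstructed, then the integral points are not Zariski dense in $W$. Otherwise $0<c_\infty<\infty$, and there is a proper closed subset $\mathcal Z_0\subset W$ such that for every proper closed subset $\mathcal Z\supset\mathcal Z_0$
$$\#\{x\in W(\Q)\cap\mathcal U\,:\,x\notin\mathcal Z,\ \HH(x)\le Y\}=\big(c_{\rm fin}\,c_\infty+o(1)\big)\,Y(\log Y)^{b-1}\,.$$
If all faces of size at least $d$ are unobstructed, then one can take $\mathcal Z_0=W\setminus X^\circ$.
\end{thm}

\begin{cor}\label{cor:spherical}
Let $\mathbf G$ be a split connected reductive group with a Borel subgroup $B$. Let $X$ be a smooth projective toroidal spherical $\mathbf G$-variety and let $D$ be a reduced $\mathbf G$-stable divisor such that $-(K_X+D)$ is big. If {\rm(A1)} and {\rm(A2)} hold, then Theorem \ref{thm:main} applies to $X\setminus D$.
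\end{cor}
\begin{proof}
The $\mathbf G$-stable prime divisors of a smooth toroidal variety have strict normal crossings, and no colour contains a $\mathbf G$-orbit. This gives (A3). A translation quotient would give $1\in\uu\cdot\O(W)$. This is impossible, because the Reynolds operator of $\mathbf G$ vanishes on $\uu\cdot\O(W)$.
\end{proof}

The proof of Theorem \ref{thm:main} needs two lemmas.

\subsection{The universal torsor}
Choose line bundles $L_1,\dots,L_\rho$ on $X$ which restrict to a basis of $\Pic(W)$. Together with the $D_j$ they form a basis of $\Pic(X)$. Let $V\to W$ be the $\Gm^\rho$-torsor whose points over $x$ are the tuples $z$ of nonzero vectors in the fibers of the $L_i^{-1}$. The point $z$ and the canonical sections of the $\O(D_j)$ determine a nonzero vector $\epsilon_{\mathcal L}(z)$ in the fiber at $x$ of any line bundle $\mathcal L$, once $\mathcal L$ is written in our basis.

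Let $s_\alpha$ be the canonical section of $\O(\Delta_\alpha)$ and let $n_\alpha(z)=s_\alpha(x)/\epsilon_{\O(\Delta_\alpha)}(z)$. Let $\omega$ be the product of $\epsilon_{\omega_X(D)}$ and the invariant form $\prod dz_i/z_i$ on the fibers. It is a nowhere vanishing form on $V$.

\begin{lemma}\label{lem:torsor}
The variety $V$ is admissible for a subgroup $G=T\ltimes U$ of $B\times\Gm^\rho$.
\end{lemma}
\begin{proof}
The bundles $L_i$ can be $B$-linearized \cite{Bri1}, so $\widetilde B=B\times\Gm^\rho$ acts on $V$. It is transitive on the preimage $V^\circ$ of $X^\circ$, with connected stabilizers. The divisors $\{n_\alpha=0\}$ are the preimages of the $\Delta_\alpha$, so they are distinct and geometrically integral.

An invertible function on $V$ is homogeneous for $\Gm^\rho$, so it trivializes a product of powers of the $L_i$ on $W$. By (A2) it is constant. It follows that $\omega$ and the $n_\alpha$ are semi-invariant. It also follows that the $n_\alpha$ form a basis of the invertible functions on $V^\circ$ modulo constants. Therefore their weights identify $\widetilde B/\widetilde HU$ with $\Gm^r$, where $\widetilde H$ is the stabilizer of a rational point. Since $\widetilde H$ is connected, the map from a maximal split torus of $\widetilde B$ onto $\Gm^r$ has a connected kernel. Let $T$ be the image of a section. Then $G=TU$ is transitive on $V^\circ$.

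Suppose that $\phi$ is a translation quotient of $V$. Its component of weight zero for $\Gm^\rho$ is a translation quotient of $W$, which contradicts (A4). Finally $r\ge1$. Otherwise $V$ is the quotient of $U$ by a proper subgroup, and a nonzero homomorphism $U\to\Ga$ vanishing on that subgroup is a translation quotient.
\end{proof}

Put $\HH_v(z)=\|\epsilon_{\omega_X(D)}(z)\|_v$. For a rational point $z$ over $x$ we have $\HH(x)=\prod_v\HH_v(z)$. If $d^\times z$ denotes the measure $\prod|dz_i/z_i|_v$ on the fibers, then
\begin{equation}\label{eq:fubini}
\omega_v=\HH_v(z)\,d^\times z\,d\tau_v(x)\,.
\end{equation}

\subsection{The volume}
Assume that there is an unobstructed face. Let $\Gamma$ be the union of the sets $D_A(\R)$ over the leading faces. Let $\Gamma'$ be the union over the obstructed faces of size at least $d$. These compact sets are disjoint, and any other real point lies on fewer than $d$ components of $D$. Let $\Xi\subset X(\R)$ be an open neighbourhood of $\Gamma$ whose closure does not meet $\Gamma'$. For $c>0$ let
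$$\mathcal R(Y,\Xi,c)=\{z\in V(\R)\,:\,x\in\Xi,\ \min_\alpha|n_\alpha(z)|\ge c,\ \HH_\infty(z)\le Y\}\,.$$

\begin{lemma}\label{lem:volume}
We have $0<c_\infty<\infty$ and, for all $\Xi$ and $c$,
$$\omega_\infty(\mathcal R(Y,\Xi,c))\sim2^\rho c_\infty\,Y(\log Y)^{b-1}\,.$$
The family $\mathcal R(Y,\Xi,c)$ is well-rounded and escapes, and so do the sets $\mathcal R_Y^+$.
\end{lemma}
\begin{proof}
Every nonzero space of sections on $X$ contains a $B$-eigenvector. Hence the $D_j$ and $\Delta_\alpha$ generate the effective cone, and the big class $L$ is a combination of all of them with positive coefficients. Consider the polyhedron $\Pi_A\subset N_A$ on which all $\nu(D_j)$ and $\nu(\Delta_\alpha)$ are at least $-C$. On $\Pi_A$ the function $\nu(L)$ is bounded below and $|\nu|\ll1+|\nu(L)|$. Therefore, for large $t$, the part of $\Pi_A$ with $t-1\le\nu(L)\le t$ has measure $O(t^{\rho+|A|-1})$.

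Let $A$ be leading. Then some $\nu\in N_A$ is positive on all $\Delta_\alpha$ and on all $D_j$ with $j\in A$. Otherwise, by linear programming duality, a nonzero effective combination of these divisors would be linearly equivalent to a combination of the $D_j$ with $j\notin A$. This would give a nonconstant regular function on the complement of the latter. So $C_A$ has dimension $b\ge1$ and $0<c_\infty<\infty$. The image of the Lebesgue measure on $C_A$ under $\nu\mapsto\nu(L)$ is $a_At^{b-1}dt$, where $(b-1)!\,a_A=\int_{C_A}e^{-\nu(L)}d\nu$.

Take a partition of unity on the closure of $\Xi$, subordinate to small charts. Consider a chart whose center lies exactly on the components $D_j$ with $j\in A$. We may assume that either $A$ is leading and the chart lies in $\Xi$, or $|A|<d$ and the chart misses $\Gamma$. Trivialize the $L_i$ on the chart. To a point $z$ we assign $\nu\in N_A$ by
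$$\nu(L_i)=\log|z_i|\,,\qquad\nu(D_j)=-\log|x_j|\quad\text{for }j\in A\,.$$
Then
$$\log\HH_\infty(z)=\nu(L)+\vartheta(x)\,,\qquad|n_\alpha(z)|=e^{\nu(\Delta_\alpha)}\,|\tilde s_\alpha(x)|\,,$$
where $\vartheta$ is continuous on the chart and $\tilde s_\alpha$ is a local equation of $\Delta_\alpha$. By \eqref{eq:fubini}, for each of the $2^{\rho+|A|}$ choices of signs, the measure $\omega_\infty$ is $\HH_\infty\varrho\,d\nu\,dx'$. On our set $\nu$ lies in some $\Pi_A$. So a chart with $|A|<d$ contributes $o(Y(\log Y)^{b-1})$.

Let $A$ be leading. By (A3), for almost every $x'$ all $\tilde s_\alpha(0,x')$ are nonzero. Fix such an $x'$. On all but a proportion $o(1)$ of the slice $\Pi_A\cap\{\nu(L)=t\}$, the numbers $\nu(\Delta_\alpha)$ and $\nu(D_j)$, $j\in A$, exceed $\sqrt t$. There $x$ tends to $(0,x')$ and the conditions $|n_\alpha|\ge c$ hold. Hence the integral over $\nu$ is asymptotic to $\varrho(0,x')\,a_A\,Y(\log Y)^{b-1}$, times the value of the cutoff function at $(0,x')$. Dominated convergence in $x'$ gives the formula.

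The group $B$ acts on $\omega_X(D)$, and $X(\R)$ is compact. So $\HH_\infty(gz)/\HH_\infty(z)\to1$ uniformly in $z$ as $g\to1$. For $g$ close to $1$ we therefore have
$$\mathcal R\big(\tfrac Y{1+\eps},\Xi^-,2c\big)\subset g\,\mathcal R(Y,\Xi,c)\subset\mathcal R\big((1+\eps)Y,\Xi^+,\tfrac c2\big)$$
with slightly smaller and larger neighbourhoods $\Xi^\mp$. The asymptotic formula does not depend on $\Xi$ or $c$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x\in X(\R)$ and suppose that the face formed by all components of $D$ through $x$ is obstructed. Then some nonconstant regular function on $W$ is bounded near $x$. Its values at the integral points have bounded denominators. So the integral points in a neighbourhood of $x$ lie on finitely many of its level sets. If no face is unobstructed, then the first claim follows by compactness. Otherwise we apply this argument to the points of $\Gamma'$. We obtain a set $\Xi$ as above and a proper closed subset $\mathcal Z_0\supset W\setminus X^\circ$ containing all the integral points outside $\Xi$. If $\Gamma'$ is empty, then we take $\Xi=X(\R)$.

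Choose compact open sets $\mathcal V_p\subset V(\Q_p)$ which are principal $(\Z_p^\times)^\rho$-bundles over the $\mathcal U_p$, with $\mathcal V_p=V(\Z_p)$ for almost all $p$. Every integral point has exactly $2^\rho$ rational lifts in $\mathcal V=\prod\mathcal V_p$. After splitting $\mathcal U$ into finitely many pieces we may assume that $\prod_p\HH_p$ is a constant $\mathsf h$ on $\mathcal V$. By \eqref{eq:fubini} we have $\omega_f(\mathcal V)=\mathsf h\,c_{\rm fin}$. On the lifts of the points of $X^\circ$ the $n_\alpha$ are nonzero and have bounded denominators, so $|n_\alpha|\ge c$ for some $c>0$. Thus the number of integral points of height at most $Y$ in $X^\circ\cap\Xi$ is
$$2^{-\rho}\,\#\big(V(\Q)\cap(\mathcal R(Y/\mathsf h,\Xi,c)\times\mathcal V)\big)\,.$$
By Lemmas \ref{lem:torsor}, \ref{lem:volume} and Theorem \ref{thm:count} this is $(c_{\rm fin}c_\infty+o(1))\,Y(\log Y)^{b-1}$.

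It remains to discard the points of $\mathcal Z$. The part of $\mathcal V$ lying over $\mathcal Z$ is compact and has measure zero. It is contained in compact open sets of arbitrarily small measure. We apply Theorem \ref{thm:count} to these sets and see that the points of $\mathcal Z\cap X^\circ\cap\Xi$ contribute $o(Y(\log Y)^{b-1})$.
\end{proof}

\begin{thebibliography}{BBDG24}

\bibitem[BBDG24]{BBDG} V.~Blomer, J.~Br\"udern, U.~Derenthal, G.~Gagliardi, \emph{The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one}, Forum Math. Sigma 12 (2024).

\bibitem[BR95]{BR} M.~Borovoi, Z.~Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995).

\bibitem[Bri18]{Bri1} M.~Brion, \emph{Linearization of algebraic group actions}, Handbook of Group Actions, Vol.~IV, 2018.

\bibitem[Bri21]{Bri2} M.~Brion, \emph{Homogeneous varieties under split solvable algebraic groups}, Indag. Math. 32 (2021).

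\bibitem[CLT10a]{CLT1} A.~Chambert-Loir, Y.~Tschinkel, \emph{Igusa integrals and volume asymptotics in analytic and adelic geometry}, Confluentes Math. 2 (2010).

\bibitem[CLT10b]{CLT3} A.~Chambert-Loir, Y.~Tschinkel, \emph{Integral points of bounded height on toric varieties}, arXiv:1006.3345.

\bibitem[CLT12]{CLT2} A.~Chambert-Loir, Y.~Tschinkel, \emph{Integral points of bounded height on partial equivariant compactifications of vector groups}, Duke Math. J. 161 (2012).

\bibitem[Cho19]{Chow} D.~Chow, \emph{The distribution of integral points on the wonderful compactification by height}, preprint, 2019.

\bibitem[DD82]{DD} H.~Daboussi, H.~Delange, \emph{On multiplicative arithmetical functions whose modulus does not exceed one}, J. London Math. Soc. 26 (1982).

\bibitem[DW24]{DW} U.~Derenthal, F.~Wilsch, \emph{Integral points on singular del Pezzo surfaces}, J. Inst. Math. Jussieu 23 (2024).

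\bibitem[DFI97]{DFI} W.~Duke, J.~Friedlander, H.~Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. 128 (1997).

\bibitem[DRS93]{DRS} W.~Duke, Z.~Rudnick, P.~Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).

\bibitem[EM93]{EM} A.~Eskin, C.~McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem[FMT89]{FMT} J.~Franke, Yu.~Manin, Y.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[Fur61]{Fur} H.~Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).

\bibitem[GOS09]{GOS} A.~Gorodnik, H.~Oh, N.~Shah, \emph{Integral points on symmetric varieties and Satake compactifications}, Amer. J. Math. 131 (2009).

\bibitem[Hoe63]{Hoe} W.~Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).

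\bibitem[IK04]{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53, 2004.

\bibitem[Kar95]{Kar} A.~A.~Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Math. 59 (1995).

\bibitem[K\'at86]{Kat} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem[Pey95]{Pey} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

\bibitem[Sal98]{Sal} P.~Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998).

\bibitem[San23]{San} T.~Santens, \emph{Manin's conjecture for integral points on toric varieties}, arXiv:2312.13914.

\bibitem[ST16]{ST} J.~Shalika, Y.~Tschinkel, \emph{Height zeta functions of equivariant compactifications of unipotent groups}, Comm. Pure Appl. Math. 69 (2016).

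\bibitem[Str01]{Str} M.~Strauch, \emph{Arithmetic stratifications and partial Eisenstein series}, in: Rational Points on Algebraic Varieties, Progr. Math. 199, 2001.

\bibitem[TBT13]{TBT} R.~Takloo-Bighash, Y.~Tschinkel, \emph{Integral points of bounded height on compactifications of semi-simple groups}, Amer. J. Math. 135 (2013).

\bibitem[TT12]{TT} S.~Tanimoto, Y.~Tschinkel, \emph{Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}, Contemp. Math. 566 (2012).

\bibitem[Tao16]{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\bibitem[Wei82]{Weil} A.~Weil, \emph{Adeles and Algebraic Groups}, Progr. Math. 23, 1982.

\bibitem[Wil23]{Wil1} F.~Wilsch, \emph{Integral points of bounded height on a log Fano threefold}, Int. Math. Res. Not. (2023).

\bibitem[Wil24]{Wil2} F.~Wilsch, \emph{Integral points of bounded height on a certain toric variety}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

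\end{thebibliography}

\end{document}
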